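\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Sh}{\mathcal S}
\newcommand{\To}{\longrightarrow}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Harr}{\mathrm{Harr}}
\newcommand{\pr}{\mathrm{pr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title[Configurations and Motivic Cohomology]{Configurations of Vectors and the
Motivic Cohomology of Fields}
\author{Claude}
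\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all rational motivic cohomology groups of an arbitrary field $F$ by
linear algebra. The groups $K_{2n-1}(F)_{\Q}$ and $K_{2n-2}(F)_{\Q}$ are
subquotients of the span of the configurations of $2n$ vectors in $F^n$, cut out
by two operations, deletion and contraction. The weights are the eigenspaces of
an explicit operator built from tilings of two zonotopes. No conjecture is
assumed. As an application, the first group whose vanishing is predicted by
Beilinson and Soul\'e and is not known is identified with the group of relations
among the five term relations, modulo two explicit families.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a field. Bloch and K\v r\'\i\v z \cite{BK} construct the Hopf algebra
$\chi_F$ of framed mixed Tate motives from a differential graded algebra
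$\N=\oplus\N(w)$ of algebraic cycles. The cohomology of this algebra is the
rational motivic cohomology of $F$:
$$H^i(\N(w))=K_{2w-i}^{(w)}(F).$$
Here $K_n^{(w)}(F)\cong gr^w_\gamma K_n(F)_{\Q}$ is the subspace of
$K_n(F)_{\Q}$ on which the Adams operation $\psi^2$ acts by $2^w$. These groups
should be the Ext groups between Tate objects. In particular they should vanish
for $i\le 0<w$, which is the Beilinson--Soul\'e conjecture.

The algebra $\N$ contains cycles of every degree and is too large to compute
with. One would like to replace it by symbols that depend on a bounded number of
elements of $F$. The combinatorial algebras of Gangl, Goncharov and Levin
\cite{GGL} and of Jafari \cite{J} are of this kind. They map to $\N$ and produce
the motivic iterated integrals, but they do not compute its cohomology. For a
general field, descriptions by such symbols are known for $K_1$, for $K_2$
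(Matsumoto), for $K_3$ \cite{Su2}, for $K_n^{(n)}$ \cite{Su1}, for
$K_{n+1}^{(n)}$ \cite{Bo}, and for the indecomposable quotient of $K_5^{(3)}$
\cite{KRS1}. For number fields they are known in all degrees \cite{KRS2}, by an
argument that uses the cohomology of arithmetic groups.

Our goal is to give such a description for every field, in all degrees and all
weights. Let $\cc^{r,s}$ be the $\Q$-vector space generated by symbols
$[v_1,\dots,v_{r+s}]$, where the $v_i$ are non-zero vectors that span $F^r$, with
the following relations. A symbol is alternating in the $v_i$. It does not change
under $\GL_r(F)$ or under $v_i\mapsto -v_i$. It is zero if the vectors can be
divided into two non-empty sets whose spans meet in $0$. There are two
differentials
$$\partial:\cc^{r,s}\To\cc^{r,s-1},\qquad \delta:\cc^{r,s}\To\cc^{r-1,s}.$$
The first is the alternating sum of the symbols obtained by omitting one vector.
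The second is the alternating sum of the symbols obtained by projecting along one
vector; a symbol with a zero vector counts as zero. Let $\cc$ be the total
complex. We prove the following.
\begin{enumerate}
\item (Theorems \ref{compare} and \ref{middle}.) We have
$H_{m}(\cc)\cong K_{m-1}(F)_{\Q}$. With all kernels and images taken in
$\cc^{n,n}$, and $n\ge 2$ in the second formula,
$$K_{2n-1}(F)_{\Q}\cong\frac{\ker\partial\cap\ker\delta}{\mathrm{im}\,\partial\delta},
\qquad
K_{2n-2}(F)_{\Q}\cong\frac{\ker\partial\delta}{\ker\partial+\ker\delta}.$$
\item (Theorem \ref{adams}.) There is an explicit endomorphism $\Psi$ of $\cc$,
which takes $[v_1,\dots,v_m]$ to a combination of minors of the families
$(v_iv_j)$ and $(v_i\wedge v_j)$, such that for all $i$ and $w$
$$H^i(\N(w))\cong\ker\bigl(\Psi-2^w \mid H_{2w-i+1}(\cc)\bigr).$$
\item (Theorems \ref{spectral} and \ref{K4}.) If $\PP$ is the same complex made
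with points of projective spaces in place of vectors, there is a spectral
sequence from $H(\PP)\otimes\Lambda F^\times_{\Q}$ to $K(F)_{\Q}$. It identifies
$H^0(\N(2))=K_4^{(2)}(F)$ with the group of relations among the five term
relations, modulo those that come from six points on a line or in a plane.
\end{enumerate}

These results do not settle the Beilinson--Soul\'e conjecture, although they
make it an elementary statement. Nor do they show that $\chi_F$ is spanned by
iterated integrals. That question concerns the multiplication of $\N$, and we do
not construct the corresponding product on $\cc$.

\begin{rem}
Complexes of vectors \emph{in general position} are due to Suslin \cite{Su1},
Beilinson, MacPherson and Schechtman \cite{BMS}, and, with both differentials,
Goncharov \cite{G1,G2}. They compute the homology of general linear groups (see
\cite{Y}), and their expected relation to motivic cohomology goes through
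Suslin's rank conjecture. We allow degenerate configurations and divide by direct
sums. With $\partial$ alone, degenerate configurations form the resolution of Lee
and Szczarba \cite{LS}, whose product is studied in \cite{AMP}. Deletion and
contraction complexes of abstract matroids appear in \cite{ABGW,BBZ}, and a double
complex of graphs that computes $K(\mathbb Z)_{\Q}$ appears in \cite{PW}.
Proposition \ref{vanish} is a form of the vanishing theorem of Galatius, Kupers
and Randal-Williams \cite{GKRW}, and contains the Koszul property of Steinberg
modules \cite{MNP}. We include a direct proof; the use of an auxiliary linear form
in it goes back to \cite{CRR,KRS1}. Finally, Grayson \cite{Gr} presents the
$K$-groups of any exact category by binary multicomplexes, and exterior powers
are defined on them in \cite{HKT}. His generators for a given $K_n(F)$ involve
vector spaces of unbounded dimension, while ours are points of one Grassmannian.
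\end{rem}

\section{A Differential Graded Algebra of Configurations}

Vector spaces over $F$ are finite dimensional, and homology has coefficients in
$\Q$. Our conventions on DGA's are in appendix A.

\begin{defn}
A configuration is a sequence $x=(v_1,\dots,v_m)$, $m\ge 0$, of vectors that span
an $F$-vector space $U_x$. Its type is $(r,s)$, where $r=\dim U_x$ and $s=m-r$.
Two configurations are isomorphic if a linear isomorphism takes each $v_i$ to
$\pm v_i'$.

For a partition $\{1,\dots,m\}=D\sqcup T\sqcup C$, the corresponding minor of $x$
is the configuration formed by the $v_i$, $i\in T$, modulo the span of the $v_i$,
$i\in C$. We say that $D$ is deleted and $C$ is contracted. We write
$x\backslash i$ and $x/i$ for the deletion and the contraction of one index.
\end{defn}

Let $\tilde\A_m$ be the $\Q$-vector space generated by the isomorphism classes of
configurations of $m$ vectors, subject to being alternating in the vectors. Direct
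sum makes $\tilde\A=\oplus\tilde\A_m$ a graded commutative algebra. Put
$$dx=\sum_{i=1}^m(-1)^{i-1}(x\backslash i-x/i).$$
A configuration is called connected if it is non-empty and is not, after
reordering, a direct sum of two non-empty configurations.

\begin{lem}
$\tilde\A$ is a DGA, freely generated by the span of the connected
configurations. The configurations with a zero vector span a differential ideal.
\end{lem}
{\bf Proof.} Operations at two different indices give the same minor in either
order, so $d^2=0$. The Leibniz rule is clear, and $d$ vanishes on $\tilde\A_1$.

Let $R_x\subseteq F^m$ be the space of linear relations among the $v_i$. A subset
$T$ and its complement give a direct sum decomposition of $x$ exactly when $R_x$
is stable under the coordinate projection onto $F^T$. Such subsets are closed
under intersections and complements. Hence $x$ is uniquely a direct sum of
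connected configurations, its components, and this gives the freeness.

If $v_i=0$, the terms $x\backslash i$ and $x/i$ cancel, and all other terms of
$dx$ contain a zero vector.\qed

\begin{defn}
Let $\A$ be the quotient of $\tilde\A$ by this ideal. It is again a free DGA. Let
$\cc=\A^+/(\A^+)^2$ be its complex of indecomposables, and $\cc^{r,s}$ the part
spanned by the configurations of type $(r,s)$.
\end{defn}

In a connected configuration with $m\ge2$, each vector is non-zero and lies in
the span of the others. So $x\backslash i$ has type $(r,s-1)$ and $x/i$ has type
$(r-1,s)$. Thus $d=\partial-\delta$, where
$$\partial x=\sum(-1)^{i-1}x\backslash i,\qquad \delta x=\sum(-1)^{i-1}x/i,\qquad
\partial^2=\delta^2=\partial\delta+\delta\partial=0.$$
Both maps vanish on $\cc_2=\cc^{1,1}$. Hence $\cc$ is the direct sum of
$\cc_1=\Q$ and the double complex $\cc_{\ge2}=\oplus_{r,s\ge1}\cc^{r,s}$.

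\begin{defn}
The Gale dual $x^*$ of $x$ is the configuration of the $m$ coordinate functions
in $R_x^\vee$.
\end{defn}

\begin{lem}\label{gale}
The map $x\mapsto x^*$ is an involution of $\cc_{\ge2}$. It takes $\cc^{r,s}$ to
$\cc^{s,r}$ and exchanges $\partial$ and $\delta$.
\end{lem}
{\bf Proof.} The space $R_{x^*}$ is the orthogonal complement of $R_x$. So
duality is an involution and preserves direct sums. The space
$R_{x\backslash i}$ is the kernel of the $i$-th coordinate on $R_x$, which gives
$(x\backslash i)^*=x^*/i$.\qed

\section{The Comparison map}

Let $\QQ$ be Quillen's category of $F$-vector spaces, recalled in appendix B. We
compute its homology with the following resolution of the constant functor.

\begin{defn}
For a vector space $U$, let $P_m(U)$ be spanned by symbols $[A;v_1,\dots,v_m]$,
where $A\subseteq U$ is a subspace and the $v_i$ are vectors of $U/A$, taken up to
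sign. They need not span $U/A$. The symbol is alternating in the $v_i$, and is zero
if some $v_i$ is zero. Put
$$d[A;v_1,\dots,v_m]=\sum(-1)^{i-1}\bigl([A;\dots,\hat v_i,\dots]-[A+Fv_i;\dots,\hat v_i,\dots]\bigr).$$
The augmentation $P_0(U)\to\Q$ sends each $[A]$ to $1$.
\end{defn}

If $U'=B_0/A_0$ is a subquotient of $U$, a subspace of $U'$ has the form $A/A_0$,
and the quotient by it is $B_0/A\subseteq U/A$. This makes $P$ a complex of
functors on $\QQ$.

\begin{lem}\label{resolution}
$P$ is a projective resolution of the constant functor $\Q$ on $\QQ$, and its
colimit is $\A$.
\end{lem}
{\bf Proof.} Giving $A$ and $v_1,\dots,v_m$ is the same as giving a configuration
$x$ and a morphism $U_x\to U$ in $\QQ$, up to an automorphism of $x$. Therefore
$P_m$ is the sum, over the configurations $x$ without zero vectors taken up to
isomorphism and reordering, of the coinvariants of
$\Q[\mathrm{Hom}_{\QQ}(U_x,-)]\otimes\mathrm{sgn}$ under a finite group. These
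are direct summands of representable functors, so they are projective. The colimit
of a representable functor is $\Q$, so the colimit of $P$ is $\A$.

Filter $P(U)$ by $\dim A$. The graded piece that belongs to $A$ is the augmented
chain complex of the simplex whose vertices are the non-zero vectors of $U/A$ up
to sign. It is acyclic if $A\ne U$, and is $\Q$ in degree $0$ if $A=U$.\qed

\begin{thm}\label{compare}
For every field $F$ and $m\ge1$ there is a natural isomorphism
$$H_m(\cc)\cong K_{m-1}(F)_{\Q}.$$
\end{thm}
{\bf Proof.} Lemma \ref{resolution} gives $H(\A)=H(B\QQ)$. The external tensor
product of $P$ with itself is a projective resolution of $\Q$ on $\QQ\times\QQ$.
Direct sum defines a natural map of augmented complexes
$$P(U)\otimes P(U')\To P(U\oplus U'),$$
whose colimit is the product of $\A$. Hence this product induces the Pontryagin
product. By (B1), $H(\A)$ is a free algebra whose indecomposables in degree $m$
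are $K_{m-1}(F)_{\Q}$. Now apply lemma \ref{harrison}(3).\qed

\medskip
We write $\pr:P(U)\to\A\to\cc$ for the natural map of complexes. It is zero in
degree $0$. The next lemma is needed in sections 5 and 6. It computes the map
$\kappa_W:H_n(G)\to K_n(F)_{\Q}$ that is attached in (B2) to a representation $W$
of a group $G$.

\begin{lem}\label{suspension}
Let $\epsilon:E\to\Q$ be a projective resolution over $\Q[G]$, and let
$h:E\to P(W)$ be a $G$-map of degree $1$ with
$$dh+hd=\epsilon\cdot([0]-[W]).$$
Then $\pr\circ h:E_G\to\cc$ induces $\kappa_W$, up to a sign that depends only on
$n$.
\end{lem}
{\bf Proof.} Let $\Sigma_G$ be the category of (B2). The functor represented by
its first object has the values $\Q$ and $\Q^2$. It maps onto the constant
functor, with kernel $\Q$ placed at the second object. So together with $E$,
shifted by one and placed at the second object, it forms a projective resolution
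of $\Q$. The equation for $h$ says that $h$ extends to a map from this resolution
to the pull-back of $P$ along $\Sigma_G\to\QQ$.\qed

\section{Reduction to the Middle Grassmannian}

In this section we show that all of the homology of $\cc$ can be read off on the
diagonal $r=s$.

Let $X(U)$ be the augmented chain complex of the simplex whose vertices are the
non-zero vectors of $U$ up to sign, graded by the number of vectors. It is acyclic
if $U\ne0$. Let $\Sh(U)$ be its quotient by the sequences that do not span $U$,
and let $\D(U)$ be the further quotient by those that are not connected. Then
\begin{equation}\label{coinv}
(\cc^{r,\bullet},\partial)=\D(F^r)_{\GL_r(F)}.
\end{equation}
For a line $L$, the homology of $\Sh(L)$ is $\Q$ in degree $1$, generated by the
class of any vector.

\begin{lem}\label{hyperplane}
Let $H\subset U$ be a hyperplane. Then concatenation
$$\bigoplus_{L\not\subset H}\Sh(L)\otimes\Sh(H)\To\Sh(U)$$
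is a quasi-isomorphism, where $L$ runs over lines.
\end{lem}
{\bf Proof.} This is clear for $H=0$, and we use induction on $\dim U$. If
$H\ne0$, both sides of the concatenation map
$$\bigoplus_{L\not\subset H}\Sh(L)\otimes X(H)\To X(U)/X(H)$$
are acyclic. Filter them by the dimension of the span. The graded map is the sum,
over the subspaces $W\not\subset H$, of the maps in the lemma for
$W\cap H\subset W$. Those with $W\ne U$ are quasi-isomorphisms, hence so is the
remaining one.\qed

\medskip
For a linear form $f$ on $U$, let $\Sh'(U,f)$ be the quotient of $\Sh(U)$ by the
sequences that have a component contained in $\ker f$. In the tensor category of
functors on pairs $(U,f)$ described in appendix A, $\Sh'$ is a free DGA. Its
indecomposables are $\D(U)$ if $f\ne0$, and $0$ if $f=0$.

\begin{lem}\label{acyclic}
$\Sh'(U,f)$ is acyclic if $\dim U\ge2$.
\end{lem}
{\bf Proof.} It is zero if $f=0$, so let $H=\ker f$ be a hyperplane. For a sequence
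in $\Sh(U)$, let $W$ be the span of its components that lie in $H$, and $U'$ the
span of the other components. The differential can only enlarge $W$. Filtering by
$\dim W$, we get the graded complex
$$\bigoplus_{U=U'\oplus W,\ W\subseteq H}\Sh'(U',f)\otimes\Sh(W).$$
The terms with $W=H$ form the subcomplex of lemma \ref{hyperplane}. The terms with
$0\ne W\ne H$ are acyclic by induction on the dimension. Therefore the term with
$W=0$ is acyclic.\qed

\begin{prop}\label{vanish}
The double complex $\cc_{\ge2}$ is $\partial$-exact at $\cc^{r,s}$ if $r>s$, and
$\delta$-exact at $\cc^{r,s}$ if $r<s$.
\end{prop}
{\bf Proof.} Let $\dim U=r\ge2$ and choose $f\ne0$. By lemma \ref{harrison}(2),
$\D(U)$ shifted by one is quasi-isomorphic to $\Harr(\Sh')(U,f)$, equivariantly
for the stabilizer of $f$. Filter the latter complex by word length. By lemma
\ref{acyclic}, only words $[L_1|\dots|L_r]$ contribute, where $U=\oplus L_i$ and
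the $L_i$ are lines on which $f\ne0$. These words have degree $2r$. So $\D(U)$ has
a single homology group $M$, in degree $2r-1$, and $M$ is the span of the words
modulo shuffles. The shuffles carry no signs, since the letters have even degree.

The stabilizer of $f$ permutes the words transitively. In the coinvariants they
are all equal, and the $(1,r-1)$-shuffle relation says that $r$ times their common
class is zero. Hence $H_0(\GL(U),M)=0$.

A spanning set of vectors has finite stabilizer, so $\D(U)$ is a complex of
projective $\Q[\GL(U)]$-modules. By (\ref{coinv}), the $\partial$-homology at
$\cc^{r,s}$ is $H_{s-r+1}(\GL(U),M)$. This is zero for $s<r$. The statement about
$\delta$ follows from lemma \ref{gale}.\qed

\begin{rem}
The module $M$ is the infinite Steinberg module of \cite{KRS1}. So the
$\partial$-homology at $\cc^{n,n}$ is the weight $n$ part of their Goncharov Lie
coalgebra, which is generated by symbols of iterated integrals. We do not use
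this.
\end{rem}

\begin{thm}\label{middle}
For every field $F$ there are natural isomorphisms
\begin{align*}
K_{2n-1}(F)_{\Q}&\cong(\ker\partial\cap\ker\delta)/\,\partial\delta\,\cc^{n+1,n+1}&&(n\ge1),\\
K_{2n-2}(F)_{\Q}&\cong\ker\partial\delta/(\ker\partial+\ker\delta)&&(n\ge2),
\end{align*}
where the kernels are taken in $\cc^{n,n}$.
\end{thm}
{\bf Proof.} Let $b$ be a chain in $\cc_{\ge2}$. Proposition \ref{vanish} allows
two ways of changing it by a boundary.
\begin{enumerate}
\item[(i)] Let $b^{r,s}$ be the component of largest $r$. Suppose that $r>s$ and
that $db$ has no component of type $(r,s-1)$. Then $\partial b^{r,s}=0$, so
$b^{r,s}=\partial e$. Subtracting $de$ replaces $b^{r,s}$ by a chain of type
$(r-1,s+1)$.
\item[(ii)] Let $b^{r,s}$ be the component of smallest $r$. If $r<s$ and $db$ has
no component of type $(r-1,s)$, we can in the same way replace $b^{r,s}$ by a chain
of type $(r+1,s-1)$.
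\end{enumerate}

These moves bring any cycle of degree $2n$ into $\cc^{n,n}$, where it is killed by
$\partial$ and $\delta$. Suppose that $c\in\cc^{n,n}$ equals $db$. Using (i) for
$r\ge n+1$ and (ii) for $r\le n-1$, we may assume $b\in\cc^{n,n+1}$. Then
$\delta b=0$, so $b=\delta e$ and $c=\partial\delta e$. Conversely
$\partial\delta e=d(\delta e)$. With theorem \ref{compare} this gives the first
formula.

A cycle of degree $2n-1$ can be brought into $\cc^{n-1,n}$, by (i) for $r\ge n$
and (ii) for $r\le n-2$. It is then of the form $\delta e$ with $e\in\cc^{n,n}$ and
$\partial\delta e=0$. So $e\mapsto\delta e$ maps $\ker\partial\delta$ onto
$H_{2n-1}(\cc)$. It kills $\ker\delta$, and also $\ker\partial$, since there
$\delta e=-de$. Suppose $\delta e=db$. Using (i) for $r\ge n+1$ and (ii) for
$r\le n-1$, we may assume $b\in\cc^{n,n}$. Then $\partial b=0$ and
$\delta(e+b)=0$, so $e\in\ker\partial+\ker\delta$.\qed

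\section{The Adams Operations}

We now find the weights. On representations $\psi^2=\Sym^2-\Lambda^2$. Neither
term is exact, but the two fail to be exact in the same way, and their difference
will give an endomorphism of $\cc$.

We write $C(Z)$ for the cellular chain complex of a polytope $Z$. Let $E$ be a
finite set. A face of the cube $I^E=[0,1]^E$ is given by a partition
$E=D\sqcup T\sqcup C$: the coordinates in $D$ are $1$, those in $C$ are $0$, and
those in $T$ are free. An ordering of $T$ orients it. A family $u=(u_e)_{e\in E}$
of vectors in $W$, given up to sign, defines a map of augmented complexes
$$c_u:C(I^E)\To P(W),\qquad (D,T,C)\mapsto[\langle u_e:e\in C\rangle;(u_e)_{e\in T}].$$

Let $(z_e)_{e\in E}$ be non-zero vectors in $\R^S$. The zonotope $Z$ that they
generate is the image of $I^E$ under $t\mapsto\sum t_ez_e$. We use three standard
facts.
\begin{enumerate}
\item[(Z1)] Let $Z^w$ be the face on which a linear form $w$ is largest. Its
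preimage is the face of $I^E$ for which $D$, $T$ and $C$ are the sets where
$w(z_e)$ is positive, zero and negative.
\item[(Z2)] Fix a linear order on $E$. The lexicographically smallest points of
the fibers of $I^E\to Z$ form a union of faces of $I^E$, called tiles, which maps
homeomorphically onto $Z$. (It is a tight coherent subdivision in the sense of
\cite{BS}.) This gives a map of complexes $C(Z)\to C(I^E)$. Let $\tau$ be the
average of these maps over all orders. By (Z1), $\tau(Z^w)$ is computed from the
generators with $w(z_e)=0$ alone.
\item[(Z3)] Let $Z'$ be generated by positive multiples of some of the $z_e$. Send
$Z^w$ to $Z'^w$ if the two have the same dimension, and to $0$ otherwise. This is a
map of augmented complexes $C(Z)\to C(Z')$, since it is dual to the subdivision of
the normal fan of $Z'$ by that of $Z$.
\end{enumerate}
Explicitly, in (Z2) there is one tile of top dimension for each $T\subseteq E$
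such that $(z_e)_{e\in T}$ is a basis of the span of all the generators. For
$e\notin T$, take the linear relation between $z_e$ and this basis in which $z_e$
has coefficient $1$. Then $e\in C$ if the first non-zero coefficient of the
relation is positive, and $e\in D$ otherwise.

For a finite set $S$, let $Z_S\subset\R^S$ be the zonotope generated by the
vectors $\mathbf e_i+\mathbf e_j$ for all unordered pairs, with $i=j$ allowed. Let
$Z_S'$ be generated by those with $i\ne j$. A family $(v_i)_{i\in S}$ of vectors in
$U$ gives three maps of augmented complexes:
\begin{align*}
a&:C(Z_S)\To C(I^S)\To P(U),&&\mbox{by (Z3) and } c_{(v_i)},\\
b&:C(Z_S)\To P(\Sym^2U),&&\mbox{by } c_{(v_iv_j)}\circ\tau,\\
b'&:C(Z_S)\To C(Z_S')\To P(\Lambda^2U),&&\mbox{by (Z3) and } c_{(v_i\wedge v_j)}\circ\tau.
\end{align*}

\begin{defn}
For $x=(v_1,\dots,v_m)$, $m\ge1$, take $S=\{1,\dots,m\}$ with the standard
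orientation of $Z_S$, and put
$$\Psi(x)=\pr\,b(Z_S)-\pr\,b'(Z_S)\in\cc_m.$$
\end{defn}

For example $\Psi[1,t]=\frac23[1,t]+\frac23[1,t^2]$ for $t\in F^\times$, and this
is homologous to $2[1,t]$.

\begin{lem}
$\Psi$ defines a linear map $\cc\to\cc$.
\end{lem}
{\bf Proof.} It is alternating, because $\tau$ is an average over all orders. A
term of $\Psi(x)$ is indexed by a set $T$ of pairs whose vectors
$\mathbf e_i+\mathbf e_j$ form a basis of $\R^S$. Every index occurs in $T$, so
$\Psi(x)=0$ if $x$ has a zero vector. Suppose that $x$ is a direct sum along
$S=S_1\sqcup S_2$. Then the families $(v_iv_j)$ and $(v_i\wedge v_j)$, and all
their minors, are direct sums of three blocks: the pairs in $S_1$, the pairs in
$S_2$, and the mixed pairs. None of these blocks spans $\R^S$. (The mixed pairs
lie in the hyperplane $\sum_{S_1}t_i=\sum_{S_2}t_i$.) So $T$ meets two blocks, and
the term vanishes in $\cc$.\qed

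\begin{prop}\label{factor}
For every family $(v_i)_{i\in S}$ we have $\pr\, b-\pr\, b'=\Psi\,\pr\, a$ on
$C(Z_S)$. In particular $\Psi$ commutes with $d$.
\end{prop}
{\bf Proof.} Both sides vanish on vertices. Let $\Phi=Z_S^w$ be a face of positive
dimension. Filter $U$ by the spans of the $v_i$ with $w_i\le t$, and let $U_t$ be
the graded pieces. The vectors with index in $S_t=\{i:w_i=t\}$ form a
configuration $x_t$ in $U_t$.

The pairs with $w_i+w_j<0$ are contracted on $\Phi$. They span the negative step
of the induced filtration of $\Sym^2U$, and likewise of $\Lambda^2U$. The pairs
with $w_i+w_j=0$ therefore give vectors in the graded pieces of degree zero,
\begin{equation}\label{graded}
\Sym^2U_0\oplus\bigoplus_{t>0}U_{-t}\otimes U_t\qquad\mbox{and}\qquad
\Lambda^2U_0\oplus\bigoplus_{t>0}U_{-t}\otimes U_t.
\end{equation}
Up to translation, $\Phi$ is the product of $Z_{S_0}$ and the zonotopes $Y_t$
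generated by the pairs in $S_{-t}\times S_t$, for those $t>0$ where this set is
non-empty. The corresponding faces of $Z_S'$ and $I^S$ are
$Z'_{S_0}\times\prod Y_t$ and $I^{S_0}$. There are three cases.

If there is no $Y_t$, then $\pr\,a(\Phi)=x_0$, and the left side is $\Psi(x_0)$ by
definition. In the other two cases $a(\Phi)=0$.

If $S_0$ is empty and there is exactly one $Y_t$, then $b(\Phi)$ and $b'(\Phi)$
are sums over the same tiles, with the same vectors $\pm v_i\otimes v_j$. So their
images in $\cc$ cancel.

Otherwise $\Phi$ has at least two factors of positive dimension. Each tile of
dimension $\dim\Phi$ uses pairs from each of them, so by (\ref{graded}) it gives a
direct sum. Hence $\pr\,b(\Phi)=\pr\,b'(\Phi)=0$.

For the last statement, apply the identity to the boundary of $Z_S$.\qed

\begin{thm}\label{adams}
Under the isomorphism of theorem \ref{compare}, $\Psi$ induces $\psi^2$. Therefore
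$$H^i(\N(w))\cong\ker\bigl(\Psi-2^w\mid H_{2w-i+1}(\cc)\bigr).$$
\end{thm}
{\bf Proof.} On $\cc_1$ the map $\Psi$ is the identity, so we consider $K_n$ for
$n\ge1$. Fix $U\ne0$ and $G=\GL(U)$. Let $S$ run over the finite sets of non-zero
vectors of $U$ up to sign. For $S\subset S'$, identify $Z_S$ with the face of
$Z_{S'}$ given by $w=0$ on $S$ and $w=1$ outside $S$. All new vectors and pairs are
deleted on this face, so $a$, $b$ and $b'$ are compatible with these inclusions.
The union $Y$ of the complexes $C(Z_S)$ is a resolution of $\Q$ by $G$-modules,
and $a,b,b'$ are $G$-maps on it. They send the $G$-invariant vertex
$y=Z_\emptyset$ to $[0]$.

Let $Y'\subset Y$ be spanned by the faces $Z_S^w$ for which the vectors with
$w_i<0$ span $U$. If $S$ spans $U$, the set of these $w$ is an open union of cones
of the normal fan, and it is star-shaped about $(-1,\dots,-1)$. The corresponding
faces form its dual cell complex, which is a deformation retract of it. So $Y'$ is
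also a resolution of $\Q$. On these faces the contracted vectors span $U$, and the
contracted pairs span $\Sym^2U$ and $\Lambda^2U$. Thus $a,b,b'$ vanish on $Y'$ in
positive degrees, and send its vertices to $[U]$, $[\Sym^2U]$ and $[\Lambda^2U]$.

Let $\epsilon:E\to\Q$ be a projective resolution over $\Q[G]$. Choose a $G$-map of
resolutions $k:E\to Y'$, and a $G$-map $h:E\to Y$ with
$dh+hd=\epsilon\cdot y-k$. Then $ah$, $bh$ and $b'h$ satisfy the hypothesis of
lemma \ref{suspension} for $U$, $\Sym^2U$ and $\Lambda^2U$. By proposition
\ref{factor} and (B3),
$$\Psi\kappa_U=\kappa_{\Sym^2U}-\kappa_{\Lambda^2U}=\psi^2\kappa_U.$$
The images of the maps $\kappa_U$ exhaust $K_n(F)_{\Q}$.\qed

\medskip
The parity of the weight has a simpler description. By lemma \ref{gale}, the
formula $\gamma x=(-1)^mx^*$ defines an involution of the complex $\cc_{\ge2}$.

\begin{prop}\label{parity}
The involution $\gamma$ acts on $K_n^{(w)}(F)$, $n\ge1$, by $(-1)^w$.
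\end{prop}
{\bf Proof.} Let $\I$ be the category of configurations indexed by finite sets,
with zero vectors allowed. A morphism $y\to x$ is a partition $D\sqcup T\sqcup C$
of the index set $S_x$, together with a bijection $S_y\to T$ and signs that induce
an isomorphism from $y$ to the minor. As in lemma \ref{resolution}, the functor
$x\mapsto C(I^{S_x})$ is a projective resolution of $\Q$ on $\I$, and its colimit
is $\tilde\A$. As in theorem \ref{compare}, $H(\tilde\A)$ is the Pontryagin algebra
of the connected commutative $H$-space $B\I$, so it is free. By lemma
\ref{harrison}(3), every class in $H(\cc_{\ge2})$ comes from $H(\tilde\A)$.

Consider the functors $u,\rho:\I\to\QQ$ given by $U_x$ and $R_x$. The maps
$c_{(v_i)}$ show that $u_*$ is induced by the projection $\tilde\A\to\A$. The
sequence
$$0\To R_x\To F^{S_x}\To U_x\To0$$
is a functor from $\I$ to the $Q$-construction of the category of exact sequences.
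By the additivity theorem \cite[\S3]{Q}, its middle term is homotopic to the sum
of $\rho$ and $u$. The middle term factors through the subcategory of linearly
independent configurations. This has no homology in degrees $\ge2$, since such
configurations have odd automorphisms. So $\rho_*=-u_*$ in degrees $\ge2$, modulo
decomposables in $H(B\QQ)$.

Gale duality is a self-equivalence of $\I$ that exchanges $C$ and $D$. It reflects
every coordinate of the cubes, so it acts on $\tilde\A$ by $\gamma$. Its composite
with $u$ is $x\mapsto R_x^\vee$. By (B3), duality on $\QQ$ induces $-\psi^{-1}$.
Hence $u_*\gamma=-\psi^{-1}\rho_*=\psi^{-1}u_*$ modulo decomposables.\qed

\section{Configurations of Points}

Let $\PP=\oplus\PP^{r,s}$ be the quotient of $\cc$ in which the vectors may be
rescaled independently. It is spanned by connected configurations of points in
projective spaces. The involution $\gamma$ descends to $\PP_{\ge2}$, and we let it
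act trivially on $\PP_1=\Q$. A configuration with a repeated point is zero. By
duality it follows that $\PP^{1,s}=\PP^{s,1}=0$ for $s\ge1$, and in particular
$\PP_2=\PP_3=0$.

\begin{thm}\label{spectral}
There is a first quadrant spectral sequence
$$E^2_{p,q}=H_p(\PP)\otimes\Lambda^qF^\times_{\Q}\ \Longrightarrow\ K_{p+q-1}(F)_{\Q}.$$
The involution $\gamma\otimes(-1)^q$ acts on it, and induces $(-1)^w$ on
$K^{(w)}(F)$. The term $E^\infty_{1,n}$ is $K_n^{(n)}(F)$.
\end{thm}
{\bf Proof.} We enlarge $\tilde\A$. A block configuration consists of lines
$L_1,\dots,L_p$, a surjection $\oplus L_i\to U$, and for each $i$ a block, that is,
a non-empty sequence of non-zero vectors of $L_i$ up to sign. Its degree is the
total number of vectors. Permuting the blocks, or the vectors within a block,
multiplies it by the sign of the resulting permutation of all the vectors. The
differential removes the vectors in turn, with alternating signs. When a vector is
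alone in its block, removing it means taking the deletion minus the contraction of
its line. This is a free DGA, and blocks of size one give $\tilde\A$.

Let $\B$ be its complex of indecomposables. The part with one block is
$\LL_0\oplus\LL_1$, according to $\dim U=0$ or $1$. Each summand is a copy of
$\LL=\Sh(F)_{F^\times}$, whose homology in degree $q+1$ is
$H_q(F^\times)=\Lambda^qF^\times_{\Q}$.

The inclusion $\cc\to\B/\LL_0$ is a quasi-isomorphism. Indeed, subspaces
$A\subseteq U$ together with blocks in lines of $U/A$ give a projective resolution
of $\Q$ on $\QQ$, as in lemma \ref{resolution}: the graded piece for $A\ne U$ is
an algebra in which $1$ is a boundary, so it is acyclic. This resolution contains
$P$, so the two colimits are quasi-isomorphic, and lemma \ref{harrison} applies.

Let $\B'$ be the kernel of the map $\B\to\LL$ that is the identity on $\LL_0$ and
on $\LL_1$, and zero for $p\ge2$. This is a map of complexes, because for $p=2$ a
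deletion lies in $\LL_1$ and the matching contraction is the same element of
$\LL_0$. We have $\cc_{\ge2}\subset\B'\cong\B/\LL_0$.

Filter $\B'$ by $p$. For $p=1$ the graded piece is the antidiagonal copy of $\LL$.
For $p\ge2$, the automorphisms of a connected ordered configuration of $p$ lines
are the scalars, since the eigenspaces of an automorphism decompose the
configuration. Such a configuration contributes the $F^\times$-coinvariants of
$\Sh(L_1)\otimes\dots\otimes\Sh(L_p)$, which is a projective resolution of $\Q$
shifted by $p$. Permutations and face maps act by maps of resolutions. So
$E^1_{p,q}=\PP_p\otimes\Lambda^qF^\times_{\Q}$ and $d^1=d\otimes1$.

Extend $\gamma$ to $\B$ as follows. Replace $L_i$ by $L_i^\vee$, each vector $v$
by the form that takes the value $1$ on $v$, and $U$ by the dual of the kernel of
$\oplus L_i\to U$; then multiply by $(-1)^p$. This is a filtered involution of the
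complex $\B$. It inverts scalars, so it acts on $E^1_{p,q}$ by
$\gamma\otimes(-1)^q$ for $p\ge2$. It exchanges $\LL_0$ and $\LL_1$ with a minus
sign. Hence it preserves $\B'$ and acts on $E^1_{1,q}$ by $(-1)^q$. Its action on
the limit is given by proposition \ref{parity}.

Finally, forgetting the division into blocks is a map of complexes
$\B/\LL_0\to\cc$, because contracting a vector in a larger block produces a zero
vector. It is a retraction, and it identifies $\LL_1$ with $\cc^{1,\bullet}$. By
lemma \ref{suspension}, applied with $E$ a shift of $\Sh(F)$, the term
$E^\infty_{1,n}$ is the image of $\kappa_F$. This is $K^{(n)}_n(F)$ by (B4).\qed

\medskip
For $k\ge4$ let $M_k=\PP^{2,k-2}$. It is spanned by the alternating symbols of $k$
distinct points of $\mathbb P^1(F)$ modulo $\PGL_2(F)$, and $\partial:M_5\to M_4$
sends five points to their five term relation. A connected configuration $y$ of
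six points in $\mathbb P^2(F)$ gives the element $\delta y+\delta y^*\in M_5$. It
is a signed sum of the projections of $y$ and $y^*$ from each of their points.

\begin{thm}\label{K4}
For every field $F$,
$$K_4^{(2)}(F)\cong\frac{\ker(\partial:M_5\to M_4)}
{\partial M_6+\{\delta y+\delta y^*:\ y\in\PP^{3,3}\}}.$$
\end{thm}
{\bf Proof.} The Gale dual of $(e_1,e_2,e_1+e_2,e_1+te_2)$ is, up to signs, the
same configuration with the first two vectors exchanged with the last two. So
$\gamma$ is the identity on $\PP_4=M_4$.

Take the invariant part of the spectral sequence of theorem \ref{spectral}. In
total degree $5$ it converges to $K_4^{(2)}(F)\oplus K_4^{(4)}(F)$, by (B4). The
columns $p=2,3$ vanish, and $E^2_{4,1}$ and $E^2_{1,3}$ have no invariants. So the
invariant part of $E^2_{5,0}=H_5(\PP)$ survives, and the only other term is
$E^\infty_{1,4}=K_4^{(4)}(F)$. Hence $K_4^{(2)}(F)$ is the homology in degree $5$
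of the $\gamma$-coinvariants of $\PP$.

We have $\PP_5=M_5\oplus\gamma M_5$ and $\PP_6=M_6\oplus\PP^{3,3}\oplus\gamma M_6$.
On $M_5$ and $M_6$ the differential is $\partial$. For $y\in\PP^{3,3}$, in the
coinvariants,
$$dy=\partial y-\delta y\equiv\gamma\partial y-\delta y=-(\delta y^*+\delta y).$$
The formula follows.\qed

\begin{rem}
One degree lower, $H_4(\PP)=M_4/\partial M_5$ is the rational pre-Bloch group, and
theorem \ref{spectral} gives an exact sequence
$$\Lambda^3F^\times_{\Q}\To K_3(F)_{\Q}\To M_4/\partial M_5\To
\Lambda^2F^\times_{\Q}\To K_2(F)_{\Q}\To0$$
of the form found by Suslin \cite{Su2}.
\end{rem}

\appendix
\section{The Harrison Complex}

We work in one of two tensor categories. The first is that of $\Q$-vector spaces.
The second consists of the functors to $\Q$-vector spaces from the groupoid of
pairs $(U,f)$, where $U$ is an $F$-vector space and $f\in U^\vee$, with
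$$(M\otimes N)(U,f)=\bigoplus_{U=U_1\oplus U_2}M(U_1,f|_{U_1})\otimes N(U_2,f|_{U_2}).$$
The K\"unneth formula holds in both. A DGA is a graded commutative algebra
$A=\mathbf 1\oplus A^+$, where $A^+$ is a complex in positive degrees whose
differential is a derivation of degree $-1$. It is called free if it is free as a
graded commutative algebra.

The bar construction of $A$ is the sum of the tensor powers of $A^+$, shifted up
by one, with the bar differential and the shuffle product. Its complex of
indecomposables is the Harrison complex $\Harr(A)$. The part of word length $k$ is
a direct summand of the $k$-th tensor power, cut out by an idempotent in the group
algebra of the symmetric group. Projection to words of length one is a map of
complexes from $\Harr(A)$ to the shift of $A^+/(A^+)^2$.

\begin{lem}\label{harrison}
\begin{enumerate}
\item $\Harr$ preserves quasi-isomorphisms.
\item If $A$ is free, the projection above is a quasi-isomorphism. So a
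quasi-isomorphism of free DGA's induces one on indecomposables.
\item In vector spaces, if $A$ and $H(A)$ are both free, then
$H(A)^+/(H(A)^+)^2\to H(A^+/(A^+)^2)$ is an isomorphism.
\end{enumerate}
\end{lem}
{\bf Proof.} For (1) filter by word length. For (2) filter by the powers of $A^+$,
which reduces us to the symmetric algebra of a complex. Both filtrations are finite
in each degree. For a symmetric algebra, (2) is the vanishing of higher Harrison
homology in characteristic zero \cite{Ba}. This is the exactness of certain
complexes of representations of symmetric groups, so it holds in both categories.
For (3), lifting free generators of $H(A)$ to cycles gives a quasi-isomorphism
$H(A)\to A$, and we apply (2).\qed

\section{The $Q$-Construction}

The objects of $\QQ$ are the finite dimensional $F$-vector spaces. A morphism
$U'\to U$ is a pair of subspaces $A\subseteq B\subseteq U$ with an isomorphism
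$U'\cong B/A$. By definition $K_n(F)=\pi_{n+1}B\QQ$. The homology of $B\QQ$ is the
derived colimit of the constant functor \cite[\S1]{Q}. We use the following
standard facts.

\begin{enumerate}
\item[(B1)] Direct sum makes $B\QQ$ a connected, homotopy associative and
commutative $H$-space. The rational homology of such a space is the free graded
commutative algebra on its rational homotopy groups \cite{MM}.

\item[(B2)] For a group $G$, let $\Sigma_G$ be the category with two objects, in
which the first has no non-trivial endomorphisms, the second has endomorphisms $G$,
and the remaining morphisms are two $G$-invariant arrows from the first to the
second. Its classifying space is the suspension of $BG_+$. A representation $W$ of
$G$ gives a functor $\Sigma_G\to\QQ$, using the two morphisms $0\to W$ with
$A=B=0$ and $A=B=W$. Passing to homology and then to indecomposables, we get for
$n\ge1$
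$$\kappa_W:H_n(G)\To K_n(F)_{\Q}.$$
By the equivalence $\Omega B\QQ\simeq\mathbb Z\times B\GL(F)^+$, this is up to sign
the map from $H_n(G)$ to the indecomposables of $H(\GL(F))$. In particular the
images of the $\kappa_{F^r}$, for $G=\GL_r(F)$, exhaust $K_n(F)_{\Q}$.

\item[(B3)] The map $\kappa_W$ is additive in exact sequences of representations.
The Adams operations are $H$-maps of $B\GL(F)^+$ that come from the operations on
representation rings \cite{Kr,So}. Hence
$$\psi^2\kappa_W=\kappa_{\Sym^2W}-\kappa_{\Lambda^2W},\qquad
\psi^{-1}\kappa_W=\kappa_{W^\vee},$$
and $\psi^k$ acts on $K_n^{(w)}(F)$ by $k^w$. The functor $U\mapsto U^\vee$ is a
covariant self-equivalence of $\QQ$ that exchanges the two morphisms $0\to W$ of
(B2). So it induces $-\psi^{-1}$ on $K_n(F)_{\Q}$.

\item[(B4)] For $n\ge2$, $K_n(F)_{\Q}$ is the sum of the $K_n^{(w)}(F)$ with
$2\le w\le n$. For all $n$, the group $K_n^{(n)}(F)$ is spanned by the symbols
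$\{a_1,\dots,a_n\}$ \cite{So,Su1}. Tensor product of lines makes
$\Sigma^\infty BF^\times_+\to K(F)$ a map of ring spectra, so for $G=F^\times$ and
$W=F$ the image of $\kappa_F$ is the span of these symbols.
\end{enumerate}

\begin{thebibliography}{ABGW}

\bibitem[ABGW]{ABGW} T. Alekseyevskaya, A. Borovik, I. Gelfand, N. White,
\emph{Matroid homology}, The Gelfand Mathematical Seminars 1996--1999,
Birkh\"auser, 2000.

\bibitem[AMP]{AMP} A. Ash, J. Miller, P. Patzt, \emph{Hopf algebras, Steinberg
modules, and the unstable cohomology of $SL_n(\mathbb Z)$ and $GL_n(\mathbb Z)$},
arXiv:2404.13776.

\bibitem[Ba]{Ba} M. Barr, \emph{Harrison homology, Hochschild homology and
triples}, J. Algebra 8 (1968).

\bibitem[BMS]{BMS} A. Beilinson, R. MacPherson, V. Schechtman, \emph{Notes on
motivic cohomology}, Duke Math. J. 54 (1987).

\bibitem[BS]{BS} L. Billera, B. Sturmfels, \emph{Fiber polytopes}, Ann. of Math.
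135 (1992).

\bibitem[BK]{BK} S. Bloch, I. K\v r\'\i\v z, \emph{Mixed Tate motives}, Ann. of
Math. 140 (1994).

\bibitem[Bo]{Bo} V. Bolbachan, \emph{On the Goncharov's conjecture in degree $m-1$
and weight $m$}, arXiv:2404.06271.

\bibitem[BBZ]{BBZ} J. Bruce, J. Bucciarelli, B. Zacovic, \emph{Explorations of
matroid complexes}, arXiv:2605.24695.

\bibitem[CRR]{CRR} S. Charlton, D. Radchenko, D. Rudenko, \emph{Multiple
polylogarithms and the Steinberg module}, preprint, 2025.

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers, O. Randal-Williams,
\emph{$E_\infty$-cells and general linear groups of infinite fields},
arXiv:2005.05620.

\bibitem[GGL]{GGL} H. Gangl, A. Goncharov, A. Levin, \emph{Multiple
polylogarithms, polygons, trees and algebraic cycles}, Proc. Sympos. Pure Math. 80
(2009).

\bibitem[G1]{G1} A. Goncharov, \emph{Explicit construction of characteristic
classes}, Adv. Soviet Math. 16 (1993).

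\bibitem[G2]{G2} A. Goncharov, \emph{Geometry of configurations, polylogarithms,
and motivic cohomology}, Adv. Math. 114 (1995).

\bibitem[Gr]{Gr} D. Grayson, \emph{Algebraic $K$-theory via binary complexes},
J. Amer. Math. Soc. 25 (2012).

\bibitem[HKT]{HKT} T. Harris, B. K\"ock, L. Taelman, \emph{Exterior power
operations on higher $K$-groups via binary complexes}, arXiv:1607.01685.

\bibitem[J]{J} A. Jafari, \emph{Algebraic cycles and motivic iterated integrals
II}, arXiv preprint, 2008.

\bibitem[Kr]{Kr} C. Kratzer, \emph{$\lambda$-structure en $K$-th\'eorie
alg\'ebrique}, Comment. Math. Helv. 55 (1980).

\bibitem[KRS1]{KRS1} A. Kupers, D. Rudenko, I. Sierra, \emph{The Goncharov Lie
coalgebra of a field}, arXiv:2606.23863.

\bibitem[KRS2]{KRS2} A. Kupers, D. Rudenko, I. Sierra, \emph{Mixed Tate motives
over number fields}, arXiv:2608.26392.

\bibitem[LS]{LS} R. Lee, R. Szczarba, \emph{On the homology and cohomology of
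congruence subgroups}, Invent. Math. 33 (1976).

\bibitem[MNP]{MNP} J. Miller, R. Nagpal, P. Patzt, \emph{Stability in the
high-dimensional cohomology of congruence subgroups}, Compos. Math. 156 (2020).

\bibitem[MM]{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras},
Ann. of Math. 81 (1965).

\bibitem[PW]{PW} P. Patzt, T. Willwacher, \emph{The graph complex and the homology
of the general linear groups revisited}, arXiv:2610.12263.

\bibitem[Q]{Q} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in
Math. 341, Springer, 1973.

\bibitem[So]{So} C. Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique},
Canad. J. Math. 37 (1985).

\bibitem[Su1]{Su1} A. Suslin, \emph{Homology of $GL_n$, characteristic classes and
Milnor $K$-theory}, Lecture Notes in Math. 1046, Springer, 1984.

\bibitem[Su2]{Su2} A. Suslin, \emph{$K_3$ of a field and the Bloch group}, Trudy
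Mat. Inst. Steklov 183 (1990).

\bibitem[Y]{Y} S. Yagunov, \emph{Homology of bi-Grassmannian complexes},
$K$-Theory 12 (1997).

\end{thebibliography}

\end{document}
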